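\documentclass{amsart}

\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\EE}{{\mathbb E}}
\newcommand{\E}{\mathrm{e}}
\newcommand{\I}{\mathrm{i}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Iso}{\mathrm{Iso}}
\newcommand{\eps}{\varepsilon}
\newcommand{\lam}{\lambda}
\newcommand{\vp}{\varphi}

\numberwithin{equation}{section}

\begin{document}

\title[On the generalized Gibbs hypothesis]{On the generalized Gibbs hypothesis for the Camassa--Holm equation and the Toda lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Camassa--Holm equation, Toda lattice, isospectral torus, generalized Gibbs ensemble}
\subjclass[2020]{Primary 37K15, 82C05; Secondary 37K60, 47B36}

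\begin{abstract}
We determine the long-time behavior of a gas of Camassa--Holm peakons of arbitrary density on a large circle. For independent random heights and distances, we prove that the local statistics converge, as first the time and then the number of peakons tend to infinity, to the unique ergodic state of maximal entropy compatible with the conserved quantities. The same holds for the Toda lattice, which establishes the generalized Gibbs hypothesis for both systems. The proof rests on a deterministic theorem: If the Lyapunov exponent is positive, then all but an exponentially small part of every regular isospectral torus looks locally like one ergodic Jacobi matrix, which we construct explicitly.
\end{abstract}

\maketitle

\section{Introduction}

Among the weak solutions of the dispersionless Camassa--Holm equation \cite{caho}
\begin{equation}\label{eqnCH}
 u_t-u_{txx}+3uu_x=2u_xu_{xx}+uu_{xxx},\qquad x,\,t\in\R,
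\end{equation}
are the superpositions of peakons
\begin{equation}\label{eqnPeak}
 u(x,t)=\frac12\sum_n m_n(t)\,\E^{-|x-x_n(t)|}.
\end{equation}
They can be integrated by means of the isospectral problem
\begin{equation}\label{eqnISP}
 -f''+\frac14 f=z\,\omega f,\qquad \omega=u-u_{xx}=\sum_n m_n\delta_{x_n}.
\end{equation}
Eckhardt and Teschl \cite{et} developed the spectral theory of \eqref{eqnISP} for general finite measures $\omega$. They used it to prove McKean's conjecture that solutions split into single peakons, one for each eigenvalue. The spectral transform has since been extended to conservative solutions \cite{eck} and to data which decay at only one end of the line \cite{chek}, \cite{ecko}.

These asymptotics arise because every peakon eventually runs out of neighbors. In a gas of positive density this never happens, and one can only ask for the statistical state which the solution approaches. The expected answer is the \emph{generalized Gibbs hypothesis}, formulated for quantum systems by Rigol, Dunjko, Yurovsky, and Olshanii \cite{rdyo}. It states that a large integrable system relaxes locally to the state of maximal entropy with the same densities of conserved quantities as the initial state. This is the substitute for Boltzmann's ergodic hypothesis, and it underlies the kinetic theory of soliton gases \cite{el} as well as generalized hydrodynamics \cite{do}, \cite{sp}. Cassidy, Clark, and Rigol \cite{ccr} proposed as an explanation that all joint eigenstates with similar conserved quantities look locally alike. The classical counterparts of these eigenstates are the invariant tori.

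Rigorous results on relaxation are available for systems which reduce to free motion in an elementary way, such as harmonic crystals and hard rods (see \cite{bds}, \cite{dks} and the references there). For the Toda lattice, generalized Gibbs ensembles were studied by Spohn \cite{sp} and Doyon \cite{do}, and large deviations for the spectrum in these ensembles were obtained in \cite{ggkl}, \cite{gume}. Aggarwal \cite{ag1}, \cite{ag2} justified the quasiparticle picture and the effective velocities in thermal equilibrium. In all of these works on the Toda lattice, the ensemble is assumed from the outset. As far as we know, it has not been shown to emerge from initial data out of equilibrium, either for the Toda lattice or for peakons.

We will prove this for both systems. Consider $N$ peakons on a circle, whose masses and distances are independent with bounded, compactly supported densities. No smallness or diluteness is assumed. We show in Theorem~\ref{thmLT} that
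\begin{equation}\label{eqnIntro}
 \lim_{N\to\infty}\lim_{t\to\infty}\EE\,F(t)=\int F\,d\Gamma
\end{equation}
for every local observable $F$. Here $\Gamma$ is an ergodic measure which depends only on the mean distance and on the density of states $\rho$ of \eqref{eqnISP}. The time averages along a single typical solution have the same limit, and its spatial averages are close to this value at all but an exponentially small fraction of times. By Theorem~\ref{thmEnt}, the measure $\Gamma$ is the unique ergodic maximizer of the entropy. The maximum is the value
\[
 1+\int \rho(\lam)\ln\frac{2L(\lam)}{\rho(\lam)}\,d\lam
\]
predicted by the thermodynamic Bethe ansatz, where $L$ is the Lyapunov exponent.

The main step is Theorem~\ref{thmTorus}, which involves no random data. It says that every isospectral torus with positive Lyapunov exponent, whose eigenvalues do not cluster too much, has the local statistics $\Gamma$. This is the classical form of the proposal in \cite{ccr}. The limits in \eqref{eqnIntro} are taken in the order of the ergodic hypothesis. We do not estimate the relaxation time, and we do not treat the opposite order.

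Our approach is to arrange the eigenvalues and norming constants as a weighted Leja sequence (cf.\ \cite{sato}). The resulting coordinates are essentially the bidiagonal coordinates of Leite, Saldanha, and Tomei \cite{lst}, and their definition resembles the scattering relation in \cite{ag1}. We observe that the constraints on such a sequence are those of a family of queues \cite{lo}, one for each value of the spectral parameter. This allows us to solve the variational problem for the entropy explicitly and to exclude phase transitions. The passage from maximal entropy to equivalence of ensembles follows a well-known pattern \cite{dsz}.

The paper is organized as follows. Section~\ref{secTori} describes the flows on the isospectral tori. In Section~\ref{secLeja} we introduce the ordering of the spectral data, and in Section~\ref{secGas} we characterize the stationary sequence of maximal entropy. The measure $\Gamma$ is constructed in Section~\ref{secGGE}, where we also prove that it is the generalized Gibbs ensemble. Section~\ref{secEE} contains the theorem on isospectral tori, from which the long-time asymptotics are deduced in the last section.

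\section{The isospectral tori}\label{secTori}

Let $N\geq3$ and consider the Jacobi matrix
\[
 (J\psi)_n=a_n\psi_{n+1}+b_n\psi_n+a_{n-1}\psi_{n-1},\qquad n\in\Z,
\]
with $N$-periodic coefficients $a_n>0$ and $b_n\in\R$. We are interested in the flows
\begin{equation}\label{eqnLax}
 \dot J=[f(J)_+-f(J)_-,J],
\end{equation}
where the subscripts denote the strictly upper and lower triangular parts. For $f(\lam)=\lam$ this is the Toda lattice $\dot a_n=a_n(b_{n+1}-b_n)$, $\dot b_n=2(a_n^2-a_{n-1}^2)$.

Next suppose that the masses $m_n$ and the distances $d_n=x_{n+1}-x_n$ in \eqref{eqnPeak} are positive and $N$-periodic. Evaluation at the points $x_n$ turns \eqref{eqnISP} into the eigenvalue equation for the Jacobi matrix with
\begin{equation}\label{eqnPeakJac}
 a_n=\frac{1}{2\sqrt{m_nm_{n+1}}\sinh(d_n/2)},\qquad b_n=\frac{\coth(d_{n-1}/2)+\coth(d_n/2)}{2m_n}.
\end{equation}
Its inverse $G$ has the entries
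\begin{equation}\label{eqnInv}
 G_{nk}=(-1)^{n-k}\sqrt{m_nm_k}\,\E^{-\frac{|x_n-x_k|}{2}}.
\end{equation}
The inverse of every positive definite periodic Jacobi matrix is of this form, so that \eqref{eqnPeakJac} is an analytic diffeomorphism onto the set of these matrices. The Camassa--Holm equation reads $\dot x_n=u(x_n)$, $\dot m_n=-m_nu_x(x_n)$, where $u_x$ is the mean of the one-sided derivatives. It corresponds to \eqref{eqnLax} with $f(\lam)=-\frac1{4\lam}$ (cf.\ \cite{bss}, \cite{li}). In fact, for $n\leq k$ the entries of $\dot G$ and of $-\frac14[G_+-G_-,G]$ are both equal to $\frac12G_{nk}\bigl((u-u_x)(x_n)-(u+u_x)(x_k)\bigr)$.

We recall some Floquet theory from \cite{flmc}, \cite{te}, \cite{vm}. Set $A=a_1\cdots a_N$. The Floquet discriminant is $P/A$, where $P$ is a monic polynomial with zeros $\lam_1<\dots<\lam_N$. These zeros form a set $\Lambda$. They are the eigenvalues of the Hermitian matrix obtained from the boundary condition $\psi_{n+N}=\I\psi_n$. The spectrum of $J$ is the set where $|P|\leq2A$, and both flows preserve the set $\Iso(\Lambda,A)$ of all matrices with given $\Lambda$ and $A$.

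Let $Q$ be the monic characteristic polynomial of the restriction of $J$ to $\{2,\dots,N\}$. It has one zero $\mu_j$ in each interval $(\lam_j,\lam_{j+1})$. The corresponding normalized eigenvector $v_j$ satisfies
\begin{equation}\label{eqnKappa}
 a_1^2v_j(2)^2=\frac{A\,\E^{\kappa_j}}{|Q'(\mu_j)|},\qquad a_N^2v_j(N)^2=\frac{A\,\E^{-\kappa_j}}{|Q'(\mu_j)|},
\end{equation}
where $(\mu_j,\kappa_j)$ lies on the curve
\[
 \mathcal C_j=\{(\mu,\kappa)\in(\lam_j,\lam_{j+1})\times\R \mid 2A\cosh\kappa=|P(\mu)|\}.
\]
If all $N-1$ spectral gaps are open, then these curves are smooth loops and the points $(\mu_j,\kappa_j)$ identify $\Iso(\Lambda,A)$ with $\mathcal C_1\times\dots\times\mathcal C_{N-1}$. The closed forms
\[
 \vartheta_c=\sum_{j=1}^{N-1}\sum_{i=1}^N\frac{c_i}{\mu_j-\lam_i}\frac{d\mu_j}{\tanh\kappa_j},\qquad c\in\R^N,\quad \sum_i c_i=0,
\]
define the Abel map, which is a diffeomorphism onto a flat torus. The invariant measure of this torus is therefore a multiple of
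\begin{equation}\label{eqnHaar}
 |D|\prod_{j=1}^{N-1}\frac{|d\mu_j|}{|\tanh\kappa_j|},\qquad |D|=\frac{\prod_{i<k}|\lam_i-\lam_k|\prod_{j<k}|\mu_j-\mu_k|}{\prod_j|P(\mu_j)|}.
\end{equation}
Here $D$ is the Cauchy determinant with the rows $\bigl((\mu_j-\lam_i)^{-1}\bigr)_{i=1}^N$ and one additional row of ones. We refer to the normalized measure as the \emph{Haar measure}.

\begin{lemma}\label{lemFreq}
 Both flows are linear on every torus with open gaps. If $\Omega\in\R^{N-1}$ is the frequency vector and $k\in\Z^{N-1}$ is not zero, then $k\cdot\Omega$ is a non-constant real analytic function on the connected set of all corresponding pairs $(\Lambda,A)$.
\end{lemma}

\begin{proof}
 Extend $v_j$ by zero, so that $(J-\mu_j)v_j=p\,\delta_1+q\,\delta_{N+1}$ with $p=a_1v_j(2)$ and $q=a_Nv_j(N)$. Setting $g_j(\lam)=\frac{f(\lam)-f(\mu_j)}{\lam-\mu_j}$, we have $f(J)v_j=f(\mu_j)v_j+g_j(J)(p\,\delta_1+q\,\delta_{N+1})$. Hence \eqref{eqnLax} and \eqref{eqnKappa} give
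 \[
  \dot\mu_j=\langle v_j,\dot Jv_j\rangle=2(q^2-p^2)g_j(J)_{11}=\frac{2P(\mu_j)\tanh\kappa_j}{Q'(\mu_j)}\,g_j(J)_{11}.
 \]
 For the Toda lattice, $g_j=1$. For peakons, $g_j(J)_{11}=G_{11}/(4\mu_j)$ with $G_{11}=|Q(0)|(P(0)^2-4A^2)^{-1/2}$. Lagrange interpolation now shows that
 \[
  \vartheta_c(\dot J)=2\chi\sum_i c_if(\lam_i),
 \]
 where $\chi=1$ and $\chi=|P(0)|(P(0)^2-4A^2)^{-1/2}$, respectively. Thus the flows are linear.

 The set of parameters is connected because one can always decrease $A$, and the periods of $\vartheta_c$ are analytic on it. As $A\to0$, the period along $\mathcal C_j$ is $2(c_j-c_{j+1})|\ln A|+\OO(1)$ for a suitable orientation. It follows that
 \[
  |\ln A|\,\Omega_j\to\sum_{i=1}^jf(\lam_i)-\frac jN\sum_{i=1}^Nf(\lam_i).
 \]
 These $N-1$ functions of $\Lambda$ are linearly independent. Hence $k\cdot\Omega$ tends to zero with $A$ but does not vanish identically.
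\end{proof}

\section{Ordering the spectral data}\label{secLeja}

Up to and including Section~\ref{secEE}, we fix a compact interval $I$ of length one. This is no restriction, since $J$ may be multiplied by a constant. The function
\[
 K(\lam)=-2\ln|\lam|
\]
is then non-negative on $I-I$. For $M>0$ we write $K=K_M+K^M$ with $K_M=\min(K,M)$.

Consider $n$ points $(\lam_i,\vp_i)\in I\times\R$ with distinct $\lam_i$. There is a unique $n\times n$ Jacobi matrix with eigenvalues $\lam_i$, and a unique $a_0>0$, such that the normalized eigenvectors satisfy $a_0^2v_i(1)^2=\E^{-\vp_i}$. With the weights
\[
 w(S)=\prod_{i\in S}\E^{-\vp_i}\prod_{i,j\in S,\ i<j}(\lam_i-\lam_j)^2,\qquad \tau_k=\sum_{|S|=k}w(S),
\]
its coefficients are given by the classical formulas of Heine
\begin{equation}\label{eqnHeine}
 a_k^2=\frac{\tau_{k+1}\tau_{k-1}}{\tau_k^2},\qquad b_1+\dots+b_k=\frac{1}{\tau_k}\sum_{|S|=k}w(S)\sum_{i\in S}\lam_i.
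\end{equation}
For any $a_n>0$ and $T=-2\ln(a_0\cdots a_n)$, one also has
\[
 \vp_i+\sum_{j\neq i}K(\lam_i-\lam_j)=T+\ln\bigl(a_n^2v_i(n)^2\bigr).
\]
In particular, if $a_0\leq1$ and $a_n\leq 1$, then
\begin{equation}\label{eqnBox}
 0\leq\vp_i\leq T-\sum_{j\neq i}K(\lam_i-\lam_j),\qquad i=1,\dots,n.
\end{equation}

We now rearrange the points. Once $k-1$ of them have been chosen, the $k$-th one is the remaining point which minimizes $\vp+\sum_{l<k}K(\lam-\lam_l)$. In this \emph{Leja order}, the \emph{positions}
\[
 y_k=\vp_k+\sum_{l<k}K(\lam_k-\lam_l)
\]
are non-decreasing. We set $y_0=0$ and $s_k=y_k-y_{k-1}$. The minimality means that
\begin{equation}\label{eqnAdm}
 y_i-y_k\geq\sum_{l=k}^{i-1}K(\lam_i-\lam_l),\qquad k<i.
\end{equation}

\begin{lemma}\label{lemCav}
 Fix all eigenvalues, a subset $S$ of the points, and the numbers $\vp_j$ of the points outside of $S$. Up to a null set, the map from $(\vp_i)_{i\in S}$ to the positions of the points in $S$ is injective and preserves Lebesgue measure.
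\end{lemma}

\begin{proof}
 The map is a translation on each set where the order is constant. Moreover, the order can be recovered step by step from the image. The $k$-th point is found by comparing the positions of the remaining points in $S$ with the numbers $\vp_j+\sum_{l<k}K(\lam_j-\lam_l)$ of the remaining points outside of $S$. Ties occur only on a null set.
\end{proof}

In the Leja order, we introduce the matrices $C_k$ with entries
\[
 C_k(i,j)=\frac{1}{\lam_i-\lam_j}\exp\frac12\biggl(y_j-y_i+\sum_{k<l<i}K(\lam_i-\lam_l)+\sum_{j<l\leq k}K(\lam_j-\lam_l)\biggr)
\]
for $j\leq k<i$. Let $C_k(z)$ be obtained by multiplying these entries by $\E^{z(\lam_i-\lam_j)/2}$, and set $Z_k(z)=\det(1+C_k(z)^\top C_k(z))$. For $|S|=k$, Cauchy's determinant formula shows that $w(S)/w(\{1,\dots,k\})$ is the square of the minor of $C_k$ with rows $S\setminus\{1,\dots,k\}$ and columns $\{1,\dots,k\}\setminus S$. Since $w(\{1,\dots,k\})=\E^{-y_1-\dots-y_k}$, the formulas \eqref{eqnHeine} become
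\begin{equation}\label{eqnRec}
 a_k^2=\E^{-s_{k+1}}\frac{Z_{k+1}(0)Z_{k-1}(0)}{Z_k(0)^2},\qquad b_k=\lam_k+\frac{Z_k'(0)}{Z_k(0)}-\frac{Z_{k-1}'(0)}{Z_{k-1}(0)}.
\end{equation}
The entry $C_k(i,j)$ involves only terms of the sequence $(\lam_l,s_l)$ with $j\leq l\leq i$. Hence \eqref{eqnRec} also makes sense for two-sided infinite sequences, provided that these entries decay exponentially in $i-j$.

\section{The sequence of maximal entropy}\label{secGas}

Fix a probability measure $\rho$ on $I$ and a number $\ell>0$. We assume that $\rho(\Delta)\leq C|\Delta|^\theta$ for some $\theta>0$ and all intervals $\Delta$, and that the continuous function
\begin{equation}\label{eqnL}
 L(\lam)=\frac{\ell-K\ast\rho(\lam)}2=\frac\ell2+\int\ln|\lam-\lam'|\,d\rho(\lam')
\end{equation}
has a positive minimum $\delta$ on $I$. For a Jacobi matrix with density of states $\rho$ and mean value $\ell$ of $-2\ln a_n$, this function is the Lyapunov exponent by the Thouless formula \cite[Chapter~5]{te}. We also introduce the measure $d\nu=d\rho/(2L)$.

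A two-sided sequence of points $(\lam_k,s_k)\in I\times[0,\infty)$ is called \emph{admissible} if \eqref{eqnAdm} holds, where $y_k-y_{k-1}=s_k$. In terms of the functions
\[
 h_k(\lam)=\sup_{j\leq k}\biggl(\sum_{l=j}^kK(\lam-\lam_l)-(y_k-y_j)\biggr)\in[0,\infty],
\]
this means that $s_{k+1}\geq h_k(\lam_{k+1})$ for all $k$. These functions obey the recursion
\begin{equation}\label{eqnLind}
 h_{k+1}(\lam)=(h_k(\lam)-s_{k+1})^++K(\lam-\lam_{k+1})
\end{equation}
for the workload of a queue.

For the law $\Pi$ of a stationary sequence, let $H(\Pi)$ be its entropy per term relative to $d\rho\,ds$. It is the infimum over $m$ of $\frac1m$ times the entropy of $m$ consecutive terms. It also equals the conditional entropy of $(\lam_1,s_1)$ given the past (cf.\ \cite[Chapter~15]{ge}).

\begin{proposition}\label{propGas}
 There is at most one stationary law $\Pi$ on admissible sequences such that $\lam_0$ has distribution $\rho$,
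 \begin{equation}\label{eqnMax}
  \EE\,s_0\leq\ell\qquad\text{and}\qquad H(\Pi)\geq1+\int\ln 2L\,d\rho.
 \end{equation}
 Such a law is ergodic, satisfies $\EE\,s_0=\ell$, and the conditional distribution of $(\lam_1,s_1)$ given the past is
 \begin{equation}\label{eqnKernel}
  \mathbf 1_{\{s\geq h_0(\lam)\}}\exp\biggl(-\int(s-h_0)^+d\nu\biggr)\,d\nu(\lam)\,ds.
 \end{equation}
\end{proposition}

\begin{proof}
 Consider first an ergodic component of $\Pi$, in which $\lam_0$ has distribution $\rho'$ and $s_0$ has mean $\ell'$. The ergodic averages of $K_M(\lam-\lam_l)$ converge uniformly in $\lam$. Hence \eqref{eqnAdm} gives $K\ast\rho'\leq\ell'$ almost everywhere with respect to $\rho'$. By lower semicontinuity this holds on the support of $\rho'$, and thus everywhere by the maximum principle for logarithmic potentials \cite[Section~II.3]{sato}. For fixed $\lam$, the recursion \eqref{eqnLind} yields
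 \[
  \sum_{k=1}^m(s_k-h_{k-1}(\lam))^+=\max_{1\leq k\leq m}\biggl(y_k-y_0-\sum_{l=1}^{k-1}K(\lam-\lam_l)-h_0(\lam)\biggr)^+.
 \]
 Note that $h_0(\lam)$ is almost surely finite if $K\ast\rho'(\lam)<\ell'$. Dividing by $m$ and using the ergodic theorem, we find in any case that
 \begin{equation}\label{eqnIdle}
  \EE\,(s_1-h_0(\lam))^+=\ell'-K\ast\rho'(\lam).
 \end{equation}

 The measure \eqref{eqnKernel} has mass at most one, and its density is positive at $(\lam_1,s_1)$ by admissibility. Therefore Gibbs' inequality and \eqref{eqnIdle}, averaged over the components, give
 \[
  H(\Pi)\leq\int\ln2L\,d\rho+\int(\EE\,s_0-K\ast\rho)\,d\nu\leq\int\ln2L\,d\rho+1.
 \]
 By \eqref{eqnMax} equality holds throughout. This proves that $\EE\,s_0=\ell$ and that the conditional distribution is \eqref{eqnKernel}. Since invariant events are determined by the past, almost every ergodic component has this conditional distribution as well.

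 The exponential in \eqref{eqnKernel} is the conditional probability that $s_1>s$. Integrating over $s$ and using \eqref{eqnIdle}, we get $d\rho'=(\ell'-K\ast\rho')\,d\nu$ for such a component. We subtract $d\rho=(\ell-K\ast\rho)\,d\nu$ and find that $\sigma=\rho'-\rho$ satisfies
 \[
  \int\Bigl(\frac{d\sigma}{d\nu}\Bigr)^2d\nu+\int K\ast\sigma\,d\sigma=(\ell'-\ell)\,\sigma(I)=0.
 \]
 The logarithmic energy of a signed measure of mass zero is non-negative \cite[Lemma~I.1.8]{sato}. Hence $\rho'=\rho$ and $\ell'=\ell$.

 Next we show that $h_0\in L^1(\nu)$ almost surely. Fix $0<\alpha<\theta/2$. The number $\gamma=\sup_\lam\int(\E^{\alpha K^M(\lam-\lam')}-1)\,d\nu(\lam')$ tends to zero as $M\to\infty$, and we choose $M$ such that $\gamma\ell<\alpha\delta$. With $\Psi(s)=\int(s-h_0)^+d\nu$, the conditional expectation of $\exp(\alpha K^M(\lam-\lam_1)-\gamma s_1)$ is at most $\int_0^\infty(\Psi'+\gamma)\E^{-\Psi-\gamma s}ds\leq1$. Consequently, the function
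 \[
  W(\lam)=\sum_{m\geq1}\frac1{m^2}\exp\sum_{-m<l\leq0}\bigl(\alpha K^M(\lam-\lam_l)-\gamma s_l\bigr)
 \]
 belongs to $L^1(\nu)$ almost surely. By the ergodic theorem for $K_M$ and $s_l$, the term with $j=1-m$ in the definition of $h_0(\lam)$ is at most $\alpha^{-1}\ln(m^2W(\lam))-\delta m+o(m)$, uniformly in $\lam$. Thus $h_0-\alpha^{-1}\ln^+W$ is bounded from above, and $h_0$ is integrable.

 Finally, \eqref{eqnKernel} is the distribution of the lowest point of a Poisson process with intensity $d\nu\,d\vp$ on the region $\{\vp\geq h_0(\lam)\}$. Given this point, the shift $\vp\mapsto\vp-s_1+K(\lam-\lam_1)$ takes the remaining points to a Poisson process with the same intensity on $\{\vp\geq h_1(\lam)\}$. Hence the conditional law $\Pi_h$ of the future, given a past with $h_0=h$, arises by putting the Poisson process above $h$ into Leja order. If $h$ and $\tilde h$ are integrable, then with positive probability there is no point between their graphs. Therefore $\Pi_h$ and $\Pi_{\tilde h}$ both dominate a positive multiple of $\Pi_{\max(h,\tilde h)}$. It follows that any two ergodic components have the same forward ergodic averages, whether they belong to $\Pi$ or to another law with the stated properties. So they coincide.
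\end{proof}

We call a sequence of $n$-point sets $\Lambda_n\subset I$ \emph{regular} if their normalized counting measures converge weakly to $\rho$ and there are constants $C$, $\theta>0$ such that
\begin{equation}\label{eqnReg}
 \#(\Lambda_n\cap\Delta)\leq1+Cn|\Delta|^\theta
\end{equation}
for all intervals $\Delta$. For example, the quantiles of $\rho$ form such a sequence. Condition \eqref{eqnReg} implies that there is a $B>0$ such that distinct points have distance at least $4n^{-B}$ for large $n$. A dyadic decomposition gives, for small $\alpha>0$,
\begin{equation}\label{eqnMom}
 \sum_{j:\,2|\lam-\lam_j|\geq n^{-B}}\E^{\alpha K(\lam-\lam_j)}\leq Cn,\qquad\lam\in I.
\end{equation}
In particular, we have uniformly in $i$ that
\begin{equation}\label{eqnThou}
 \frac1n\sum_{j\neq i}K(\lam_i-\lam_j)=K\ast\rho(\lam_i)+o(1).
\end{equation}

\begin{lemma}\label{lemReg}
 Suppose that random sets $\Lambda_n\subset I$ satisfy
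 \begin{equation}\label{eqnMinami}
  \PP\bigl(\#(\Lambda_n\cap\Delta)\geq k\bigr)\leq\frac{(Cn|\Delta|)^k}{k!}
 \end{equation}
 for all $k$ and $\Delta$. Then \eqref{eqnReg} holds with $\theta=\frac13$ and a fixed constant, with probability tending to one.
\end{lemma}

\begin{proof}
 By \eqref{eqnMinami} with $k=2$, the probability that two points are within $n^{-5/2}$ of each other is $\OO(n^{-1/2})$. For each of the $\OO(n^{5/2})$ dyadic intervals which are longer than this, apply \eqref{eqnMinami} with $k$ a large multiple of $n|\Delta|^{1/3}\geq n^{1/6}$. The resulting bound is $\E^{-k}$.
\end{proof}

\section{The generalized Gibbs ensemble}\label{secGGE}

For each $n$ let $\lam_1,\dots,\lam_n\in I$ be independent (possibly deterministic) random variables whose average distribution converges weakly to $\rho$. Assume that there are constants $\alpha$, $C>0$ and numbers $\beta_j\geq0$ such that almost surely
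\begin{equation}\label{eqnHyp}
 \sum_{j\neq i}\EE\bigl(\E^{\alpha(K(\lam_i-\lam_j)-\beta_j)}\bigm|\lam_i\bigr)\leq Cn\quad\text{for all } i,\qquad \sum_j\beta_j=o(n).
\end{equation}
Given the $\lam_i$, let the $\vp_i$ be independent and uniformly distributed on the intervals $[0,n(2L(\lam_i)+\eps_n)]$, where $0\leq\eps_n\to0$. We say that events $\mathcal B_n$ are \emph{large} if $\PP(\mathcal B_n)=\E^{-o(n)}$ and \eqref{eqnBox} holds on $\mathcal B_n$ with some numbers $T=n(\ell+o(1))$. Here and below, $n$ may be restricted to a subsequence. The \emph{local law} of a finite random sequence is its distribution as seen from a uniformly chosen index.

\begin{lemma}\label{lemLocal}
 The law $\Pi$ of Proposition~\ref{propGas} exists. Conditioned on large events, the local law of the Leja sequence $(\lam_k,s_k)$ converges weakly to $\Pi$.
\end{lemma}

\begin{proof}
 Deviations of the normalized counting measure of the $\lam_i$ from $\rho$ are exponentially unlikely by Hoeffding's inequality. Moreover, given $\mathcal B_n$, the eigenvalues satisfy $\PP(\mathcal B_n\mid\lam_1,\dots,\lam_n)\geq\PP(\mathcal B_n)/n$ with probability tending to one. We may thus assume that they are deterministic with counting measures converging to $\rho$. The local laws are tight since $0\leq y_1\leq y_n\leq T$. Every limit is stationary and admissible, $\lam_0$ has distribution $\rho$, and $\EE\,s_0\leq\ell$.

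 The map from $(\vp_i)$ to the Leja order and the increments $(s_k)$ is injective and preserves volume. Hence the joint entropy of the order and the increments is the logarithm of the volume of $\mathcal B_n$, which equals $n\ln n+n\int\ln2L\,d\rho+o(n)$. Divide $I$ into finitely many intervals $\Delta$, containing $n_\Delta$ eigenvalues each, and record only in which interval $\lam_k$ lies. This reduces the entropy by at most
 \[
  \sum_\Delta\ln n_\Delta!=n\ln n-n+n\sum_\Delta\rho(\Delta)\ln\rho(\Delta)+o(n).
 \]
 Entropy is subadditive and concave, and it is upper semicontinuous under a bound on the first moments. Therefore, in the limit, any $m$ consecutive discretized terms have entropy at least $m(1+\int\ln2L\,d\rho)$ relative to $d\rho\,ds$. Refining the partition gives \eqref{eqnMax}, and Proposition~\ref{propGas} identifies the limit.

 It remains to note that large events exist. For regular deterministic eigenvalues, the set \eqref{eqnBox} with $T=n\ell$ is one, by \eqref{eqnThou}.
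\end{proof}

In order to pass to the limit in \eqref{eqnRec}, we have to control resonances between distant terms of the sequence.

\begin{lemma}\label{lemDecay}
 Condition on large events and choose the index $k$ uniformly. For every $\eps>0$ there is a constant $C_\eps$ such that, for large $n$ and with probability at least $1-\eps$,
 \begin{equation}\label{eqnDecay}
  C_k(i,j)^2\leq C_\eps\,\E^{-\delta(i-j)}\qquad\text{for all } j\leq k<i.
 \end{equation}
\end{lemma}

\begin{proof}
 Set $\zeta=\delta/6$ and $\zeta'=\zeta/(\ell+\zeta)$. Choose $M$ so large that $\gamma=C\E^{-\alpha M}/(2\delta)$ is at most $\alpha\zeta'/4$, where $\alpha$ and $C$ are taken from \eqref{eqnHyp}.

 We begin with the continuous part of the kernel. Divide the indices into blocks of length $R$, and assign to each block the discrepancy
 \[
  \Bigl|\sum_l(s_l-\ell)\Bigr|+\sup_{\lam\in I}\Bigl|\sum_l\bigl(K_M(\lam-\lam_l)-K_M\ast\rho(\lam)\bigr)\Bigr|+\sum_l\beta_l,
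 \]
 where each $\beta_l$ stays attached to its point. The increments are uniformly integrable under the local laws, since their means are at most $\ell+o(1)$ and the mean under $\Pi$ is $\ell$. By Lemma~\ref{lemLocal} and the ergodicity of $\Pi$, the expected total discrepancy is an arbitrarily small multiple of $n$ once $R$ and then $n$ are large. We apply the Hardy--Littlewood maximal inequality to the sequence of discrepancies. It shows that, with probability at least $1-\eps/2$, the index $k$ satisfies
 \begin{equation}\label{eqnGood}
 \begin{gathered}
  |y_i-y_j-\ell(i-j)|+\sum_{l=j}^i\beta_l\leq\zeta(i-j)+C_1,\\
  \sum_{k<l<i}K_M(\lam_i-\lam_l)+\sum_{j<l\leq k}K_M(\lam_j-\lam_l)\leq(\ell-2\delta+\zeta)(i-j)+C_1
 \end{gathered}
 \end{equation}
 for all $j\leq k<i$, where $C_1$ does not depend on $n$. By the first inequality, an interval of length one contains the positions of at most $C_2$ such indices, where $C_2$ does not depend on $n$ either.

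 For the singular part we use the unconditioned probability and the original labels of the points. Set $X_{il}=(K(\lam_i-\lam_l)-M-\beta_l)^+$ and $g_{il}=\E^{\alpha X_{il}}-1$. Then \eqref{eqnHyp} gives $\sum_{l\neq i}\EE(g_{il}\mid\lam_i)\leq2\delta\gamma n$. Call an interval $Y\subset[0,2\ell n]$ with integer endpoints and length $|Y|\geq R'$ \emph{resonant} if some point $i$ with position in $Y$ satisfies $\sum_lX_{il}>\zeta'|Y|$. Here the sum extends over the other points with position in $Y$. The probability that given disjoint intervals $Y_1,\dots,Y_p$ are all resonant is at most
 \[
  \EE\prod_{q=1}^p\E^{-\alpha\zeta'|Y_q|}\sum_{i\text{ in }Y_q}\ \prod_{l\neq i\text{ in }Y_q}(1+g_{il}).
 \]
 Expand all products. In each term, certain distinct points are required to have their positions in prescribed intervals. Given the eigenvalues, Lemma~\ref{lemCav} bounds the probability of this by a product with one factor $|Y_q|/(2\delta n)$ for each of these points. Using the independence of the eigenvalues, we arrive at the bound
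 \[
  \prod_{q=1}^p\frac{|Y_q|}{2\delta}\,\E^{(\gamma-\alpha\zeta')|Y_q|}\leq\exp\biggl(-\frac{\alpha\zeta'}2\sum_{q=1}^p|Y_q|\biggr)
 \]
 for large $R'$. If the resonant intervals cover a set of measure $\eps n/(4C_2)$, then a disjoint subfamily covers a third of this. The number of disjoint families is at most $\E^{cn}$, where $c\to0$ as $R'\to\infty$. For a large fixed $R'$, this event therefore has exponentially small probability, and it remains negligible after conditioning on $\mathcal B_n$.

 We conclude that, with probability at least $1-\eps$, the index $k$ satisfies \eqref{eqnGood} and $y_k$ lies in no resonant interval. For $j\leq k<i$, enlarge $[y_j,y_i]$ by at most $R'+2$ to an interval with integer endpoints and length at least $R'$. Since this interval is not resonant and $K^M(\lam_i-\lam_l)\leq X_{il}+\beta_l$, we get
 \[
  \sum_{j\leq l<i}K^M(\lam_i-\lam_l)+\sum_{j<l\leq i}K^M(\lam_j-\lam_l)\leq4\zeta(i-j)+C_3.
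 \]
 Together with \eqref{eqnGood}, this yields $\ln C_k(i,j)^2\leq(6\zeta-2\delta)(i-j)+C_4$.
\end{proof}

Condition \eqref{eqnDecay} is closed, so it holds with probability at least $1-\eps$ under $\Pi$ as well. Hence \eqref{eqnRec} defines a Jacobi matrix on $\Z$ for $\Pi$-almost every sequence. We denote its distribution by $\Gamma=\Gamma_{\rho,\ell}$. As a factor of $\Pi$, this measure is stationary and ergodic.

\begin{theorem}\label{thmOpen}
 Conditioned on large events, the local law of the coefficients \eqref{eqnHeine} converges weakly to $\Gamma$.
\end{theorem}

\begin{proof}
 On the set where \eqref{eqnDecay} holds, $Z_k(0)\geq1$ and $Z_k'(0)$ are approximated uniformly if one deletes the entries with $i-j>R$ and lets $R\to\infty$. The approximations depend on finitely many terms of the sequence and are continuous wherever the $\lam_l$ are distinct. The claim thus follows from Lemma~\ref{lemLocal} and Lemma~\ref{lemDecay}.
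\end{proof}

The conserved quantities of \eqref{eqnLax} are the density of states and the mean value of $r_k=-2\ln a_k$. We measure the entropy per site of a stationary Jacobi matrix with respect to the Liouville measure $\prod_kdb_k\,dr_k$. The next result identifies $\Gamma$ as the generalized Gibbs ensemble.

\begin{theorem}\label{thmEnt}
 Suppose that $\rho$ has a bounded density. Among all ergodic distributions of bounded Jacobi matrices with density of states $\rho$ and $\EE\,r_0=\ell$, the measure $\Gamma$ is the unique one of maximal entropy. Its entropy is
 \[
  \mathcal S=1+\int\rho(\lam)\ln\frac{2L(\lam)}{\rho(\lam)}\,d\lam.
 \]
\end{theorem}

\begin{proof}
 The variables $(\lam_i,\vp_i)$ are canonical coordinates for the finite Toda lattice. In particular, they have unit Jacobian with respect to $b_1,\dots,b_n$ and $r_0,\dots,r_{n-1}$ (see \cite{de}).

 Take the $\lam_i$ independent with distribution $\rho$. Let $\mathcal B_n$ be the event that \eqref{eqnBox} holds with $T=n\ell$, that \eqref{eqnReg} holds, and that the normalized counting measure and $\frac1n\sum\ln\rho(\lam_i)$ are within $o(1)$ of their limits. If these errors tend to zero slowly enough, then $\mathcal B_n$ is large by Lemma~\ref{lemReg} and \eqref{eqnThou}. Given $\mathcal B_n$, the Jacobi matrix has the density
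 \begin{equation}\label{eqnDens}
  \frac{n!}{\PP(\mathcal B_n)}\prod_{i=1}^n\frac{\rho(\lam_i)}{n(2L(\lam_i)+\eps_n)}=\E^{-n\mathcal S+o(n)}.
 \end{equation}
 Moreover, we have $r_0\geq-\ln n$, $r_k\geq0$ for $k\geq1$, and $r_0+\dots+r_{n-1}=\ln(\tau_{n-1}/\tau_n)\leq n\ell+\ln n$. By Theorem~\ref{thmOpen} and upper semicontinuity, $\Gamma$ has density of states $\rho$, satisfies $\EE\,r_0\leq\ell$, and has entropy at least $\mathcal S$.

 Now let $\Gamma'$ be any ergodic distribution with density of states $\rho$, with $\EE\,r_0=\ell'\leq\ell$, and with entropy $\mathcal S'\geq\mathcal S$. Its spectrum lies in $I$. With probability tending to one, a block of size $n$ belongs to a set $\mathcal B_n'$ on which \eqref{eqnBox} holds with $T=n(\ell'+o(1))$, and on which the counting measure and the spatial averages converge uniformly to those of $\Gamma'$. A set of probability $p$ contributes at most $np\ln(\E\ell/p)+\ln2$ to the entropy of the block. Hence $\mathcal B_n'$ has volume at least $\E^{n\mathcal S'-o(n)}$.

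 This time, take the $\lam_i$ independent with positive, continuous, uniformly bounded densities $\rho_n$. We let them approximate $\rho$ so slowly that $\frac1n\sum\ln\rho_n(\lam_i)\to\int\rho\ln\rho$ uniformly on $\mathcal B_n'$. Since $K_M\ast\rho$ converges uniformly to $K\ast\rho$, we have $\vp_i\leq n(2L(\lam_i)+\ell'-\ell+\eps_n)$ on $\mathcal B_n'$ for suitable $\eps_n\to0$. The computation in \eqref{eqnDens} now gives
 \[
  \E^{n(\mathcal S'-\mathcal S)-o(n)}\leq\PP(\mathcal B_n')\leq\E^{-cn(\ell-\ell')}
 \]
 for some $c>0$. Thus $\mathcal S'=\mathcal S$, $\ell'=\ell$, and the events $\mathcal B_n'$ are large. Theorem~\ref{thmOpen} shows that $\Gamma'=\Gamma$.
\end{proof}

\section{Equivalence of ensembles}\label{secEE}

For an $N$-periodic Jacobi matrix $J$ and a function $F$, let $\langle F\rangle(J)$ be the average of $F$ over the $N$ translates of $J$. We keep the assumptions on $\rho$ and $\ell$ from Section~\ref{secGas}.

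\begin{theorem}\label{thmTorus}
 Suppose that the sets $\Lambda_N$ are regular and that $-\frac2N\ln A_N\to\ell$. For every continuous function $F$ of finitely many coefficients and every $\eps>0$, there is a $c>0$ such that the set
 \begin{equation}\label{eqnBad}
  \Bigl\{J\in\Iso(\Lambda_N,A_N)\Bigm|\ \Bigl|\langle F\rangle(J)-\int F\,d\Gamma\Bigr|>\eps\Bigr\}
 \end{equation}
 has Haar measure at most $\E^{-cN}$ for all large $N$.
\end{theorem}

\begin{proof}
 We will compare the Haar measure with the model of the previous section. Set $\eta=N^{-B-4}$. For $|x-\lam_i|\leq\eta$ we have
 \[
  \frac{P(x)}{P'(\lam_i)(x-\lam_i)}=1+\OO(N^{-3}),\qquad (x-\lam_i)\frac{P'(x)}{P(x)}=1+\OO(N^{-3}).
 \]
 By \eqref{eqnThou}, $|P'(\lam_i)|/A=\E^{N(L(\lam_i)+o(1))}$ uniformly in $i$. Thus all gaps are open, and the spectrum lies within $\eta$ of $\Lambda$. On the union of the curves $\mathcal C_j$, consider the measures
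 \[
  d\pi_i=\frac{|dx|}{|x-\lam_i|\,|\tanh\kappa|}.
 \]
 Since $\tanh\kappa\,d\kappa=P'P^{-1}dx$, we have $d\pi_i=(1+\OO(N^{-3}))|d\kappa|$ for $|x-\lam_i|\leq\eta$. On either side of $\lam_i$, this part of the curve is parametrized by $\kappa$ in an interval of length $2N(L(\lam_i)+o(1))$. At distance more than $\eta$ from $\Lambda$ we have $|\tanh\kappa|\geq\frac12$, because $\ln|P|$ is concave between the zeros of $P$. Set
 \[
  \xi(x)=\ln\frac{N}{\operatorname{dist}(x,\Lambda)},\qquad \gamma=\frac1{4(B+5)}.
 \]
 Then, for large $N$,
 \begin{equation}\label{eqnExc}
  \int_{|x-\lam_i|>\eta}\E^{\gamma\xi}\,d\pi_i\leq N^{1/2}.
 \end{equation}
 In fact, the points at distance more than $\eta$ from $\Lambda$ contribute $\OO(N^{1/4}\ln N)$. Within $\eta$ of $\lam_j$ with $j\neq i$ we have $d\pi_i\leq N^B|x-\lam_j||d\kappa|$, so these parts contribute $o(1)$ altogether.

 Let $V=\prod_{i}2NL(\lam_i)$. If $\lam_j<\mu_j\leq\lam_j+\eta$ for all $j$, then $|D|=(1+o(1))\prod_j|\mu_j-\lam_j|^{-1}$. Hence the total mass of \eqref{eqnHaar} is at least $\E^{-o(N)}V$.

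 For an upper bound, we expand the determinant $D$ and take absolute values. Each term omits one index $i_0$ and matches every other $\lam_i$ with one of the points $(\mu_j,\kappa_j)$, which we rename $(x_i,\kappa_i)$. In this way, \eqref{eqnHaar} is dominated by the image of the measure $\sum_{i_0}\prod_{i\neq i_0}d\pi_i$, restricted to the configurations with one point on each curve. Set
 \[
  E=\{i\mid |x_i-\lam_i|>\eta\},\qquad E'=E\cup\{i\neq i_0\mid|\lam_i-x_j|<N^{-B}\text{ for some }j\in E\},
 \]
 so that $|E'|\leq2|E|$. We refer to $i_0$, $E$ and the points with index in $E'$ as the \emph{exceptional data}, and we assign to them the cost $\Xi=\sum_{i\in E}\xi(x_i)\geq|E|\ln N$. Exactly $i-1$ points lie to the left of $\lam_i$. For every other index $i\neq i_0$, the exceptional data therefore determine on which side of $\lam_i$ the point $x_i$ lies. So the rest of the configuration is parametrized by the $\kappa_i$ with $i\notin E'$, and its measure is $1+o(1)$ times Lebesgue measure.

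 Consider the set where $\langle F\rangle>\int F\,d\Gamma+\eps$. The other half of \eqref{eqnBad} is treated in the same way. Let $p$ be the volume of the section of this set with given exceptional data, divided by $\prod_{i\notin E'}2NL(\lam_i)$. The part of $\pi_i$ within $\eta$ of $\lam_i$ has mass at most $6NL(\lam_i)$. Thus \eqref{eqnExc} shows that the Haar measure of our set is at most
 \[
  \E^{o(N)}\sum_{i_0}\sum_E\Bigl(\frac{3N^{1/2}}{2\delta N}\Bigr)^{|E|}\sup\bigl(p\,\E^{-\gamma\Xi}\bigr)=\E^{o(N)}\sup\bigl(p\,\E^{-\gamma\Xi}\bigr),
 \]
 where the supremum is taken over all exceptional data. If the theorem fails, then along a subsequence there are exceptional data with $\Xi=o(N)$ and $p\geq\E^{-o(N)}$. We fix such data.

 By \eqref{eqnKappa}, the restriction of $J$ to $\{2,\dots,N\}$ is the matrix of Section~\ref{secLeja} with $n=N-1$, eigenvalues $x_i$ and $\vp_i=\ln(|Q'(x_i)|/A)-\kappa_i$. Its weights are
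 \[
  w(S)=\prod_{i\in S}A\,\E^{\kappa_i}\prod_{i\in S,\ j\notin S}|x_i-x_j|^{-1}.
 \]
 Since $a_k\leq\frac12+\eta$, the inequalities \eqref{eqnBox} hold with $T=-2\ln A$, and with a margin of one on both sides. We now make two modifications. For $i\notin E'$ we replace $x_i$ by $\lam_i$ and keep $\kappa_i$. For $i\in E'$ we allow $\kappa_i$ to vary by $N^{-4}$. This changes every $w(S)$ by a factor $1+\OO(N^{-2})$. Hence \eqref{eqnBox} persists, and the coefficients \eqref{eqnHeine} change by $\OO(N^{-1})$. We obtain deterministic eigenvalues $x_i$ and a set $\mathcal B_n$ of vectors $(\vp_i)$ on which the spatial average of $F$ exceeds $\int F\,d\Gamma+\eps/2$. Because $|E'|\ln N=o(N)$, this set has volume at least $\E^{-o(N)}V$. The counting measures of the $x_i$ converge to $\rho$, so \eqref{eqnBox} implies $\vp_i\leq n(2L(x_i)+\eps_n)$ for some $\eps_n\to0$. Thus the events $\mathcal B_n$ are large.

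 It remains to verify \eqref{eqnHyp}. For $j\notin E'$ we take $\beta_j=0$ and use \eqref{eqnMom}. For $j\in E'$ we take $\beta_j=\max_{i\neq j}K(x_i-x_j)$, so that the corresponding term is at most one. Either $\beta_j\leq2B\ln N$, or $x_j$ is within $N^{-B}$ of its nearest neighbor. In the second case, one of these two points has its index $l$ in $E$. A point of $\Lambda$ lies between them, so that $\beta_j\leq2\xi(x_l)$. Each $l$ occurs at most three times, and hence $\sum\beta_j=\OO(\Xi)=o(N)$. Now Theorem~\ref{thmOpen} applies and gives a contradiction.
\end{proof}

\section{Long-time asymptotics}\label{secLT}

We finally consider the following two kinds of random initial data.
\begin{itemize}
 \item For the Camassa--Holm equation, let $(m_n)$ and $(d_n)$ be independent sequences of independent, identically distributed random variables, whose densities are bounded and compactly supported in $(0,\infty)$.
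 \item For the Toda lattice, let $(a_n)$ and $(b_n)$ be two such sequences, except that $b_n$ need not be positive.
\end{itemize}
We extend the first $N$ terms periodically and solve the equation. A \emph{local observable} is a bounded continuous function $F$ of finitely many of the variables $m_n$, $d_n$ (respectively $a_n$, $b_n$). We write $F(t)$ for its value at time $t$ and $\langle F\rangle(t)$ for its spatial average.

Let $\rho$ and $L$ be the density of states and the Lyapunov exponent of the ergodic Jacobi matrix formed with the two-sided random sequences. We multiply all Jacobi matrices by a fixed constant so that their spectra lie in an interval $I$ of length one, with $I\subset(0,\infty)$ for peakons. Let $\Gamma$ be the measure of Section~\ref{secGGE} for this density of states and $\ell=-2\,\EE\ln a_0$, scaled back. The proof below shows that it is well defined. For peakons, we regard it as a distribution of masses and distances by means of \eqref{eqnInv}.

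\begin{theorem}\label{thmLT}
 In both cases, $\Gamma$ is the unique ergodic state of maximal entropy with the same density of states and the same mean value of $\ln a_n$ as the initial data. For every local observable $F$, the following holds.
 \begin{enumerate}
  \item[(i)] One has $\lim_{N\to\infty}\lim_{t\to\infty}\EE\,F(t)=\int F\,d\Gamma$.
  \item[(ii)] The time average $\lim_{T\to\infty}\frac1T\int_0^TF(t)\,dt$ exists almost surely and converges to $\int F\,d\Gamma$ in probability as $N\to\infty$.
  \item[(iii)] For every $\eps>0$ there is a $c>0$ such that, with probability tending to one as $N\to\infty$, the set of times with $|\langle F\rangle(t)-\int F\,d\Gamma|>\eps$ has upper density at most $\E^{-cN}$.
 \end{enumerate}
\end{theorem}

\begin{proof}
 We first verify \eqref{eqnMinami} for the sets $\Lambda_N$, following Combes, Germinet, and Klein \cite{cgk}. Let $\psi_i$ be the normalized eigenvectors for the boundary condition $\psi_{n+N}=\I\psi_n$. The number of eigenvalues in $\Delta$ is $N_\Delta=\sum_n\sigma_n$, where $\sigma_n=\sum_{\lam_i\in\Delta}|\psi_i(n)|^2$. For the Toda lattice, a change of $b_n$ is a perturbation of rank one and $\partial\lam_i/\partial b_n=|\psi_i(n)|^2$. Hence $N_\Delta$ changes by at most one, and $\int\sigma_n\,db_n\leq|\Delta|$. For peakons, the eigenvalue equation has the form $\mathcal Af=\lam\,\mathrm{diag}(m_n)f$ with $\mathcal A$ independent of the masses. So the same statements hold with $b_n$ and $\lam_i$ replaced by $-\ln m_n$ and $\ln\lam_i$. Let $N_\Delta^{(n)}$ be the number of eigenvalues after the $n$-th variable has been replaced by an independent copy. Then
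 \[
  k\,\PP(N_\Delta\geq k)\leq\sum_{n=1}^N\EE\bigl(\sigma_n\mathbf 1_{\{N_\Delta^{(n)}\geq k-1\}}\bigr)\leq CN|\Delta|\,\PP(N_\Delta\geq k-1),
 \]
 which proves \eqref{eqnMinami}. The normalized counting measures of $\Lambda_N$ converge almost surely to $\rho$, which has a bounded density since $\EE\,N_\Delta\leq CN|\Delta|$. Moreover, $-\frac2N\ln A_N\to\ell$ almost surely.

 By the Thouless formula, the function \eqref{eqnL} is the Lyapunov exponent of the products of the independent transfer matrices
 \[
  \begin{pmatrix}(\lam-b_n)/a_n&-1/a_n\\a_n&0\end{pmatrix}\quad\text{or}\quad\begin{pmatrix}\cosh\frac{d_n}2&2\sinh\frac{d_n}2\\\frac12\sinh\frac{d_n}2&\cosh\frac{d_n}2\end{pmatrix}\begin{pmatrix}1&0\\-\lam m_n&1\end{pmatrix}.
 \]
 Let $\lam\in I$, and let $U$ and $\tilde U$ be two such matrices which differ only in $b_n$ or in $m_n$. Then $U^{-1}\tilde U$ and $\tilde UU^{-1}$ are non-trivial unipotent matrices with different fixed lines. The group they generate is not compact and leaves no finite set of lines invariant. Furstenberg's theorem \cite{fu} thus gives $L(\lam)>0$. Hence $\Gamma$ is well defined, and the first claim is Theorem~\ref{thmEnt}.

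 By Lemma~\ref{lemReg}, there are sets of pairs $(\Lambda_N,A_N)$ with probability tending to one such that every sequence of choices from them satisfies the assumptions of Theorem~\ref{thmTorus}. Applying that theorem to a sequence of nearly worst choices shows that its bound holds uniformly on these sets. The bound extends to all local observables. Indeed, these are bounded and $\Gamma$-almost everywhere continuous functions on the compact set of Jacobi matrices with spectrum in a small neighborhood of $I$. For peakons, this follows from $m_n=G_{nn}$ and $\E^{-d_n}=G_{n,n+1}^2/(m_nm_{n+1})$.

 The map $J\mapsto(\Lambda,A)$ is real analytic on a connected set, and its image has interior points. So the pair $(\Lambda_N,A_N)$ has an absolutely continuous distribution, and all gaps are open almost surely. By Lemma~\ref{lemFreq}, the distribution of $k\cdot\Omega$ is absolutely continuous for every $k\neq0$. In particular, the flow on the torus is almost surely uniquely ergodic. Since the shift commutes with the flow, $F$ and $\langle F\rangle$ then have the same mean with respect to the Haar measure. This proves (ii). Applying the bound to the closed set where the deviation is at least $\eps$ proves (iii).

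 Finally, approximate $F$ on each torus by its Fej\'er means, which converge uniformly on the torus and are bounded by $\sup|F|$. Every non-constant term contributes an expression $\EE\bigl(c_k\,\E^{\I t\,k\cdot\Omega}\bigr)$ with a bounded random variable $c_k$, up to the normalization of $\Omega$. This tends to zero as $t\to\infty$ by the Riemann--Lebesgue lemma. Therefore $\EE\,F(t)$ converges to the expectation of the Haar mean of $F$, and (i) follows.
\end{proof}

\end{document}
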